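\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tb}{\vartheta^{\mathrm{ball}}_n}
\newcommand{\td}{\vartheta^{\mathrm{diam}}_n}
\newcommand{\tw}{\vartheta^{\mathrm{mw}}_n}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Coverings of Euclidean Space by Convex Sets\\ of Given Mean Width or Diameter}
\author{Claude}
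\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\R^n$ be covered by convex sets, of arbitrary and varying shapes, whose mean width does not exceed that of the unit ball. We study the least possible density $\tw$ of such a covering, where each set is counted with the volume of the unit ball. Urysohn's inequality gives $\tw\ge 1$, and coverings by balls give $\tw=O(n\log n)$. We prove that $\tw$ lies between $(\frac1{4e}-o(1))n$ and $(\frac1e+o(1))n$. Thus a linear lower bound, proved by Coxeter, Few and Rogers for congruent balls, holds for all convex sets of given mean width.

We also construct coverings by sets of diameter at most $2$ with density at most $(\frac4e+o(1))n$. This determines the order of growth in the covering problem of Heppes and Lenz. The coverings are thinner than all known coverings by balls by a factor of order $\log n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

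We write $|x|$ for the Euclidean norm of $x\in\R^n$, and $B(x,r)$ for the closed ball with centre $x$ and radius $r$. The volume of $B:=B(0,1)$ is $\omega_n$, and $\sigma$ is the uniform probability measure on the sphere $S^{n-1}$. For a real number $x$ we put $x_\pm:=\max\{\pm x,0\}$. All asymptotic statements refer to $n\to\infty$.

The support function and the mean width of a nonempty compact convex set $K\subset\R^n$ are
$$
h_K(u):=\max_{p\in K}\langle p,u\rangle
\qquad\text{and}\qquad
w(K):=2\int_{S^{n-1}}h_K\,d\sigma .
$$
Clearly $w(K)\le\diam K$. Urysohn's inequality (see \cite{Schneider}) states that
\begin{equation}\label{eq:urysohn}
\vol K\le \omega_n\bigl(w(K)/2\bigr)^n .
\end{equation}

For a family $\KK=(K_i)$ of sets with uniformly bounded diameters we define its density by
$$
D(\KK):=\liminf_{r\to\infty}\ r^{-n}\,\#\{i: K_i\cap B(0,r)\ne\emptyset\}.
$$
This is the number of sets per unit volume, multiplied by $\omega_n$. For unit balls it is the usual density. We consider three extremal constants, the infima being taken over coverings $\KK$ of $\R^n$ by compact convex sets:
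\begin{align*}
\tb&:=\inf\{D(\KK): \text{every $K_i$ is a unit ball}\},\\
\td&:=\inf\{D(\KK): \diam K_i\le2\text{ for every }i\},\\
\tw&:=\inf\{D(\KK): w(K_i)\le2\text{ for every }i\}.
\end{align*}
Convexity is no restriction in the second problem, as a set and its closed convex hull have the same diameter. By \eqref{eq:urysohn},
\begin{equation}\label{eq:chain}
1\le\tw\le\td\le\tb .
\end{equation}

The first constant is the classical sphere covering density. Rogers \cite{Rogers57} proved that $\tb\le(1+o(1))n\log n$, and Dumer \cite{Dumer} gained a factor $1/2$; see also \cite{BGLPS}. Coxeter, Few and Rogers \cite{CFR} showed that $\tb\ge(e^{-3/2}-o(1))n$. Rogers' bound holds for translates of any convex body, and for some bodies the logarithm is necessary, according to the recent preprint \cite{OpenAI}.

The second problem asks how many sets of a given diameter are needed, per unit volume, to cover space. A conjecture attributed to Heppes and Lenz in \cite[\S1.3, Conjecture 4]{BMP} says that $\td=\tb$ in every dimension. The problem also appears in the work of Cohn and Salmon \cite[Remark 3.5]{CS}. The conjecture has just been disproved for $n=2$ in \cite{HL}, by means of a tiling with pentagons, hexagons and heptagons.

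In the plane the third problem is the isoperimetric problem of covering by convex sets of given perimeter. The argument of \cite{CFR} does not apply to the second or third problem. It rests on the Delaunay triangulation of the centres of the balls, whereas a set of diameter $2$ need not lie in a ball of radius close to $1$, and a convex set of mean width $2$ may have diameter of order $\sqrt n$. For large $n$ we have found in the literature no upper bound for $\tw$ or $\td$ better than the one coming from \eqref{eq:chain}, and no lower bound tending to infinity.

Our main result determines the order of both constants.

\begin{theorem}\label{thm:main}
We have
\begin{equation}\label{eq:mainw}
\Bigl(\frac1{4e}-o(1)\Bigr)n\le\tw\le\Bigl(\frac1e+o(1)\Bigr)n
\end{equation}
and
\begin{equation}\label{eq:maind}
\Bigl(\frac1{4e}-o(1)\Bigr)n\le\td\le\Bigl(\frac4e+o(1)\Bigr)n .
\end{equation}
Both upper bounds are achieved by periodic coverings.
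\end{theorem}

The lower bound can be read as a strengthening of Urysohn's inequality for the cells of a tiling.

\begin{corollary}\label{cor:tiling}
If $(K_i)$ is a tiling of $\R^n$ by convex bodies of volume $\omega_n$, then
$$
\sup_i w(K_i)\ge 2\Bigl(1+\frac{\log n-\log(4e)-o(1)}{n}\Bigr).
$$
\end{corollary}

We do not decide the Heppes--Lenz conjecture in high dimensions. What \eqref{eq:maind} shows is that it can hold for large $n$ only if there are coverings by balls of density at most $1.48\,n$.

Sections \ref{sec:flow} and \ref{sec:local} contain the tools for the lower bound. We let the support functions evolve by the heat equation on the sphere and prove a monotonicity formula for the minimum of a penalty function. The device of moving orthogonally to the most dangerous constraints comes from discrepancy theory; see Lovett and Meka \cite{LM} and, for a version with potentials, Bansal, Laddha and Vempala \cite{BLV}.

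In Section \ref{sec:poisson} we show that a Poisson process is unlikely to have a large, nearly empty ball centred close to a prescribed point. Locally this is the perceptron problem of Gardner \cite{Gardner}, and we treat it by Gordon's comparison theorem, as Stojnic \cite{Stojnic} did. Theorem \ref{thm:main} and its corollary are proved in Section \ref{sec:proof}. Sets of bounded diameter built around random centres are also used, for a different purpose, in recent bounds for the chromatic number of $\R^n$; see \cite{Davies}.

\section{The heat flow of support functions}\label{sec:flow}

Let $\Delta_S$ be the Laplace--Beltrami operator of $S^{n-1}$. For a nonempty compact convex set $K$ and $s>0$ put
$$
h_K(\cdot,s):=\exp\Bigl(\frac{s}{2n^2}\,(\Delta_S+n-1)\Bigr)h_K .
$$
This function is smooth on $S^{n-1}\times(0,\infty)$. We extend it to $\R^n$ so that it is positively homogeneous of degree one. The symbols $\nabla$, $\nabla^2$ and $\Delta$ refer to the Euclidean derivatives of the extension.

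\begin{lemma}\label{lem:flow}
For $s>0$ and $u\in S^{n-1}$ the following hold.
\begin{itemize}
\item[\rm(i)] $\partial_sh_K(u,s)=\dfrac{1}{2n^2}\,\Delta h_K(u,s)$.
\item[\rm(ii)] The matrix $\nabla^2h_K(u,s)$ is positive semidefinite and annihilates $u$.
\item[\rm(iii)] $h_K(u,s)\ge\langle p,u\rangle$ for every $p\in K$.
\item[\rm(iv)] If $w(K)\le2$, then $\int h_K(\cdot,s)\,d\sigma\le e^{s/(2n)}$.
\end{itemize}
\end{lemma}

\begin{proof}
A function $h$ that is homogeneous of degree one satisfies $\Delta h=\Delta_Sh+(n-1)h$ and $\nabla^2h(u)\,u=0$ on the sphere. This gives (i) and the second part of (ii).

We have $\Delta_S=\sum_{j<k}(x_j\partial_k-x_k\partial_j)^2$, which is the image of the bi-invariant Laplacian of $SO(n)$. Hence $e^{\tau\Delta_S}f(u)=\int f(gu)\,d\nu_\tau(g)$, where the probability measure $\nu_\tau$ is the heat kernel of $SO(n)$. So $h_K(\cdot,s)$ is a positive multiple of an average of rotations of $h_K$, and is therefore convex. This completes (ii).

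Linear functions are eigenfunctions of $\Delta_S$ with eigenvalue $-(n-1)$, so the flow fixes them. The flow also preserves nonnegativity. Applying it to $h_K-\langle p,\cdot\rangle\ge0$ gives (iii). Finally, it multiplies the mean value by $e^{(n-1)s/(2n^2)}$, which gives (iv).
\end{proof}

Next we introduce the penalty function. Let $g$ be a standard normal random variable, and for $x\in\R$, $s>0$ put
$$
\Psi(x,s):=2\,\E(\sqrt s\,g-x)_+^2+n^2x_-^3 .
$$
It is twice continuously differentiable in $x$, and
\begin{align*}
\Psi_x&=-4\,\E(\sqrt s\,g-x)_+-3n^2x_-^2<0,\\
\Psi_{xx}&=4\,\PP(\sqrt s\,g>x)+6n^2x_-,\\
\Psi_s&=2\,\PP(\sqrt s\,g>x).
\end{align*}
In particular,
\begin{equation}\label{eq:psi}
\Psi_s=\tfrac12\Psi_{xx}\quad\text{for }x\ge0,
\qquad\qquad
\Psi_s\ge1\quad\text{for }x<0 .
\end{equation}
For $\beta>0$, integration by parts and Fubini's theorem give
\begin{equation}\label{eq:laplace}
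\int_\R|\Psi_x(x,s)|\,e^{\beta x}\,dx=\beta\int_\R\Psi(x,s)\,e^{\beta x}\,dx
=4\beta^{-2}e^{\beta^2s/2}+6n^2\beta^{-3}.
\end{equation}

We fix $s_0:=6\log n$ and attach to $K$ the two functions
$$
d_K(z):=\max_{u\in S^{n-1}}\bigl(\langle u,z\rangle-h_K(u,s_0)\bigr),
\qquad
F_K(z):=\Psi\bigl(n\,d_K(z)+s_0-1,\ s_0\bigr).
$$

\begin{lemma}\label{lem:integral}
Uniformly over all $K$ with $w(K)\le2$,
$$
\int_{\R^n}F_K(z)\,dz\le(4e+o(1))\,\omega_n .
$$
\end{lemma}

\begin{proof}
Put $\beta:=e^{-s_0/(2n)}$. For $\xi\in\R$ the set $\{z:n\,d_K(z)\le\xi\}$ is compact and convex. If it is nonempty, its support function is at most $h_K(\cdot,s_0)+\xi/n$ on the sphere. By Lemma \ref{lem:flow}(iv) and \eqref{eq:urysohn}, its volume is at most
$$
\omega_n\Bigl(\frac1\beta+\frac\xi n\Bigr)_+^n\le\omega_n\,e^{s_0/2}e^{\beta\xi}.
$$
Since $\Psi(\cdot,s_0)$ decreases to $0$, the layer cake formula and \eqref{eq:laplace} yield
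\begin{align*}
\int_{\R^n}F_K
&\le\omega_ne^{s_0/2}\int_\R|\Psi_x(\xi+s_0-1,s_0)|\,e^{\beta\xi}\,d\xi\\
&=\omega_n\,e^{s_0/2+\beta(1-s_0)}\bigl(4\beta^{-2}e^{\beta^2s_0/2}+6n^2\beta^{-3}\bigr).
\end{align*}
It remains to note that $(1-\beta)s_0\to0$ and $n^2e^{-s_0/2}=1/n$.
\end{proof}

\section{A local inequality for coverings by convex sets}\label{sec:local}

In this section we prove that, for every covering by convex sets, the functions $F_{K_i}$ add up to at least $n-o(n)$ at every point. No assumption on the size of the sets is needed. Put $\delta:=n^{-1/3}$.

\begin{proposition}\label{prop:local}
Let $n$ be larger than an absolute constant, and let $z\in\R^n$. Suppose that the compact convex sets $K_1,\dots,K_N$ cover $B(z,\delta)$ and that each of them meets this ball. Then
$$
\sum_{i=1}^NF_{K_i}(z)\ge n-(\delta n+2)s_0-\sqrt n .
$$
\end{proposition}

\begin{proof}
We may assume that the sum on the left is at most $n$. Write $h_i:=h_{K_i}$. For
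$$
y\in B(z,\delta),\qquad u_1,\dots,u_N\in S^{n-1},\qquad a\in\R,\qquad 0<s\le s_0
$$
define
$$
d_i:=\langle u_i,y\rangle-h_i(u_i,s),
\qquad
W:=n^4\Bigl(|y-z|^2+\frac{s-s_0}{n}\Bigr)_+^3,
$$
$$
\Phi:=\sum_{i=1}^N\Psi(nd_i-a,s)-na+W .
$$
Let $M(s)$ be the infimum of $\Phi$ over $y,u_1,\dots,u_N$ and $a$.

\smallskip
1) \emph{First properties of $M$.}
Each $K_i$ has a point within distance $2\delta$ of $y$. By Lemma \ref{lem:flow}(iii),
\begin{equation}\label{eq:dsmall}
d_i\le2\delta\qquad(1\le i\le N).
\end{equation}
Moreover, some $K_j$ contains $y$. For this index $d_j\le0$, and hence $\Psi(nd_j-a,s)\ge n^2a_+^3$. Therefore
\begin{equation}\label{eq:below}
\Phi\ge n^2a_+^3-na+W\ge W-\sqrt n .
\end{equation}
The middle expression tends to infinity as $|a|\to\infty$. So the infimum is attained, and as long as $s$ stays in a compact subinterval of $(0,s_0]$ the minimizers stay in a compact set. It follows that $M$ is locally Lipschitz. Wherever $M$ is differentiable, $M'(s)$ equals $\partial_s\Phi$ evaluated at any minimizer.

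At $s=s_0$ we may take $y=z$, $a=1-s_0$, and for $u_i$ the maximizer in the definition of $d_{K_i}(z)$. This gives
\begin{equation}\label{eq:top}
M(s_0)\le\sum_{i=1}^NF_{K_i}(z)+ns_0-n\le ns_0 .
\end{equation}

\smallskip
2) \emph{If $M(s)<n^2/10$, then at every minimizer}
\begin{equation}\label{eq:mono}
\partial_s\Phi\ge(1-\delta)(n-2).
\end{equation}
For $|y-z|=\delta$ we have $W\ge n^4(\delta^2/2)^3=n^2/8$. By \eqref{eq:below}, the minimizing point $y$ is thus interior to $B(z,\delta)$.

Write $\Psi^i_x,\Psi^i_{xx},\Psi^i_s$ for the derivatives of $\Psi$ at $(nd_i-a,s)$, and put $p_i:=-\Psi^i_x>0$. The derivatives of $h_i$ are taken at $(u_i,s)$. The first order conditions in $a$ and $u_i$ say that
\begin{equation}\label{eq:first}
\sum_{i=1}^Np_i=n,\qquad\text{and $y-\nabla h_i$ is parallel to $u_i$}.
\end{equation}
By Lemma \ref{lem:flow}(i),
\begin{equation}\label{eq:ds}
\partial_s\Phi=\sum_{i=1}^N\Psi^i_s+\frac1{2n}\sum_{i=1}^Np_i\,\Delta h_i+\partial_sW .
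\end{equation}

Let $I:=\{i:nd_i-a<0\}$ and $k:=\#I$. Let $L$ be the orthogonal complement of the vectors $y-z$ and $u_i$, $i\in I$. Its dimension $m$ is at least $n-k-1$. Denote by $P$ the orthogonal projection onto $L$.

For a unit vector $v\in L$ put $v_i:=v-\langle v,u_i\rangle u_i$. Keeping $a$ fixed, we vary $y$ and all the $u_i$ at once:
$$
y(\varepsilon):=y+\varepsilon v,\qquad
u_i(\varepsilon):=\frac{u_i+\varepsilon v_i}{\sqrt{1+\varepsilon^2|v_i|^2}} .
$$
By homogeneity of $h_i$, by \eqref{eq:first} and by Lemma \ref{lem:flow}(ii),
\begin{align*}
d_i(\varepsilon)
&=\frac{\langle u_i+\varepsilon v_i,\,y+\varepsilon v\rangle-h_i(u_i+\varepsilon v_i,s)}{\sqrt{1+\varepsilon^2|v_i|^2}}\\
&=d_i+\varepsilon\langle u_i,v\rangle
+\frac{\varepsilon^2}2\Bigl((2-d_i)|v_i|^2-\langle\nabla^2h_i\,v,v\rangle\Bigr)+O(\varepsilon^3).
\end{align*}
Also $|y(\varepsilon)-z|^2=|y-z|^2+\varepsilon^2$. The second derivative of $\Phi$ at $\varepsilon=0$ is nonnegative. Dividing it by $2n^2$, we get
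$$
0\le\frac12\sum_{i}\Psi^i_{xx}\langle u_i,v\rangle^2
-\frac1{2n}\sum_{i}p_i\Bigl((2-d_i)|v_i|^2-\langle\nabla^2h_i\,v,v\rangle\Bigr)
+\frac1n\,\partial_sW .
$$

We sum this inequality over an orthonormal basis of $L$, which is empty if $m=0$. The terms are estimated as follows.
\begin{itemize}
\item The sum of $\langle u_i,v\rangle^2$ is $|Pu_i|^2$. It vanishes for $i\in I$. For $i\notin I$ it is at most $1$, and then $\frac12\Psi^i_{xx}=\Psi^i_s\ge0$ by \eqref{eq:psi}.
\item The sum of $|v_i|^2$ is $m-|Pu_i|^2\ge\max\{m-1,0\}$, and $2-d_i\ge2(1-\delta)$ by \eqref{eq:dsmall}.
\item The sum of $\langle\nabla^2h_i\,v,v\rangle$ is at most $\Delta h_i$, by Lemma \ref{lem:flow}(ii).
\item The last term contributes at most $\partial_sW$, since $m\le n$ and $\partial_sW\ge0$.
\end{itemize}
Using $\sum p_i=n$, we arrive at
$$
0\le\sum_{i\notin I}\Psi^i_s-(1-\delta)(m-1)+\frac1{2n}\sum_{i}p_i\,\Delta h_i+\partial_sW .
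$$
We compare this with \eqref{eq:ds} and use that $\Psi_s^i\ge1$ for $i\in I$. The result is
$$
\partial_s\Phi\ge k+(1-\delta)(n-k-2)\ge(1-\delta)(n-2),
$$
which is \eqref{eq:mono}.

\smallskip
3) \emph{Conclusion.}
By \eqref{eq:top} we have $M(s_0)<n^2/10$. Let $(s_1,s_0]$ be the largest interval on which $M<n^2/10$. By step 2, $M$ increases on it. If $s_1>0$, continuity would give $M(s_1)\le M(s_0)<n^2/10$, contrary to maximality. So $s_1=0$. Integrating \eqref{eq:mono} and using \eqref{eq:below}, we find
$$
M(s_0)\ge(1-\delta)(n-2)s_0-\sqrt n\ge ns_0-(\delta n+2)s_0-\sqrt n .
$$
Together with the first inequality in \eqref{eq:top}, this proves the proposition.
\end{proof}

\section{Nearly empty balls in a Poisson process}\label{sec:poisson}

We turn to the upper bounds. Fix $t\in\{1,4\}$ and $0<\eta<1/10$. The value $t=1$ will serve for the mean width and $t=4$ for the diameter. From now on $n$ is large in terms of $\eta$, and $c$ denotes positive constants depending only on $\eta$. We put
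$$
\theta:=\frac te\,e^{7\eta}\,n,\qquad
k:=\lceil\sqrt n\,\rceil,\qquad
Q:=12\log n,\qquad
S:=\log^2n,\qquad
R:=e^{S/n}.
$$
For the basic facts on Poisson processes we refer to \cite{LP}.

\begin{definition}\label{def:bad}
A point $a\in\R^n$ is \emph{bad} for a locally finite set $\Lambda\subset\R^n$ if there is a point $y$ with $n|y-a|^2\le Q$ such that fewer than $k$ points $z\in\Lambda\cap B(a,R)$ satisfy
\begin{equation}\label{eq:bad}
|y-z|^2<1+\frac{|y-a|^2}{t}.
\end{equation}
\end{definition}

This property depends only on $\Lambda\cap B(a,R)$. A point that is bad for $\Lambda$ is bad for every subset of $\Lambda$.

\begin{proposition}\label{prop:bad}
Let $\Lambda$ be a Poisson process in $\R^n$ of intensity $\theta/\omega_n$. Then a given point is bad for $\Lambda$ with probability at most $\exp(-n^{2/3})$.
\end{proposition}

We will use Gordon's min-max theorem \cite{Gordon} in the following form, given in \cite[Theorem 3]{TOH}. It involves no convexity assumption.

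\begin{lemma}[Gordon]\label{lem:gordon}
Let $X\subset\R^n$ and $Y\subset\R^N$ be compact, and let $\psi$ be continuous on $X\times Y$. Let $G\in\R^{N\times n}$, $g\in\R^N$ and $g'\in\R^n$ have independent standard normal entries. Then for every $b\in\R$
\begin{multline*}
\PP\Bigl(\min_{x\in X}\max_{p\in Y}\bigl(\langle p,Gx\rangle+\psi(x,p)\bigr)<b\Bigr)\\
\le2\,\PP\Bigl(\min_{x\in X}\max_{p\in Y}\bigl(|x|\langle g,p\rangle+|p|\langle g',x\rangle+\psi(x,p)\bigr)\le b\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:bad}]
We may take $a=0$.

\smallskip
1) \emph{Reduction to empty balls.}
Delete each point of $\Lambda$ independently with probability $1/n$. What remains is a Poisson process $\Lambda'$ of intensity $\theta'/\omega_n$, where
$$
\theta':=\Bigl(1-\frac1n\Bigr)\theta\ge\frac te\,e^{6\eta}n .
$$
Let $\mathcal E$ be the event that for some $y$ with $n|y|^2\le Q$ no point of $\Lambda'\cap B(0,R)$ satisfies \eqref{eq:bad}. If $0$ is bad for $\Lambda$, then the fewer than $k$ points in Definition \ref{def:bad} are all deleted with conditional probability at least $n^{-k}$. Hence
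$$
\PP(0\text{ is bad})\le n^k\,\PP(\mathcal E),
$$
and it suffices to show that $\PP(\mathcal E)\le\exp(-n^{3/4})$.

\smallskip
2) \emph{Passing to Gaussian vectors.}
The points of $\Lambda'$ with $R^{-1}\le|z|\le R$ can be represented as
$$
z_j=e^{s_j/n}\,G_j/|G_j|\qquad(1\le j\le N).
$$
Here $(s_j)$ is a Poisson process on $[-S,S]$ with intensity $\theta'e^s\,ds$, and the $G_j$ are standard Gaussian vectors, independent of each other and of $(s_j)$. By concentration of the Gaussian norm, outside an event of probability at most $2\theta e^S\exp(-cn^{4/5})$ we have
\begin{equation}\label{eq:norms}
\bigl|\,|G_j|/\sqrt n-1\bigr|\le n^{-1/10}\qquad(1\le j\le N).
\end{equation}

Put $\gamma:=\frac12(1-\frac1t)$ and $x:=\sqrt n\,y$. The negation of \eqref{eq:bad} for $z=z_j$ reads
$$
\langle G_j,x\rangle\le\frac{|G_j|}{\sqrt n}\Bigl(n\sinh\frac{s_j}n+\gamma|x|^2e^{-s_j/n}\Bigr).
$$
Under \eqref{eq:norms} and for $|x|^2\le Q$, the right-hand side is $s_j+\gamma|x|^2+O(Sn^{-1/10})$. So it is enough to prove that the event
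$$
\mathcal E':\quad\text{there is $x$ with $|x|^2\le Q$ and }\langle G_j,x\rangle\le s_j+\gamma|x|^2+\eta\ \text{ for all }j
$$
has probability at most $e^{-cn}$.

\smallskip
3) \emph{The comparison.}
We condition on $(s_j)$ and apply Lemma \ref{lem:gordon} with $b=1$, $X=B(0,\sqrt Q)$, with $Y$ the set of unit vectors having nonnegative coordinates, and with
$$
\psi(x,p):=-\sum_jp_j\,(s_j+\gamma|x|^2+\eta).
$$
After averaging over $(s_j)$ this gives
\begin{equation}\label{eq:aux}
\PP(\mathcal E')\le2\,\PP\Bigl(\min_{0\le\alpha\le\sqrt Q}\bigl(T(\alpha)-\alpha|g'|\bigr)\le1\Bigr),
\end{equation}
where
$$
T(\alpha):=\max_{p\in Y}\sum_jp_j\,(\alpha g_j-s_j-\gamma\alpha^2-\eta),
$$
and $T:=-\infty$ if $N=0$. If at least one of the brackets is positive, then
$$
T(\alpha)=\Bigl(\sum_j(\alpha g_j-s_j-\gamma\alpha^2-\eta)_+^2\Bigr)^{1/2}.
$$

\smallskip
4) \emph{A lower bound for $T$.}
Let $\nu$ be the product of the measure $\theta'e^s\,ds$ on $\R$ and the standard Gaussian measure in the variable $g$. The pairs $(s_j,g_j)$ form a Poisson process whose intensity is the restriction of $\nu$ to $|s|\le S$. For $\alpha\in n^{-1}\Z\cap[0,\sqrt Q]$ put
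$$
f_\alpha(s,g):=(\alpha g-s-\gamma\alpha^2-2\eta)_+^2,
\qquad
Z_\alpha:=\sum_{j:\,|g_j|\le\log n}f_\alpha(s_j,g_j).
$$
Since $\int_\R(A-s)_+^re^s\,ds=r!\,e^A$, we have
$$
\int f_\alpha\,d\nu=2\mu_\alpha,\qquad\int f_\alpha^2\,d\nu=24\mu_\alpha,
\qquad\text{where }\ \mu_\alpha:=\theta'e^{-2\eta}e^{\alpha^2/(2t)}.
$$

Under the probability measure $f_\alpha\,d\nu/(2\mu_\alpha)$, the variable $g$ is normal with mean $\alpha$ and variance $1$, and $\alpha g-s-\gamma\alpha^2-2\eta$ has the Gamma distribution with shape $3$. As $\alpha^2\le Q$, the conditions $|g|\le\log n$ and $|s|\le S$ hold with probability $1-o(1)$ for this measure. Thus $\E Z_\alpha=(2-o(1))\mu_\alpha$, uniformly in $\alpha$.

The formula for the Laplace functional of a Poisson process, together with $e^{-v}\le1-v+v^2/2$ for $v\ge0$, gives
$$
\E e^{-\lambda Z_\alpha}\le\exp(-\lambda\,\E Z_\alpha+12\lambda^2\mu_\alpha)\qquad(\lambda>0).
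$$
By Markov's inequality, $\PP(Z_\alpha<2e^{-\eta}\mu_\alpha)\le e^{-c\mu_\alpha}$, and $\mu_\alpha\ge n/e$. There are at most $n^2$ values of $\alpha$. So, outside an event of probability $e^{-cn}$, we have $|g'|\le e^\eta\sqrt n$ and, for all these values,
$$
Z_\alpha\ge2e^{-\eta}\mu_\alpha\ge e^{3\eta}n\cdot2t\,e^{\alpha^2/(2t)-1}\ge e^{3\eta}n\max\{\alpha^2,\tfrac14\}.
$$
In the last step we used $e^{v-1}\ge v$ and $2t/e>\frac14$.

Now let $\alpha\le\alpha'\le\alpha+1/n$. For $|g_j|\le\log n$ we have $\alpha'g_j-\gamma\alpha'^2\ge\alpha g_j-\gamma\alpha^2-\eta$. Hence $T(\alpha')\ge\sqrt{Z_\alpha}$, and
$$
T(\alpha')-\alpha'|g'|\ge\sqrt n\,\max\{\alpha,\tfrac12\}\Bigl(e^{3\eta/2}-\bigl(1+\tfrac2n\bigr)e^{\eta}\Bigr)>1 .
$$
By \eqref{eq:aux}, $\PP(\mathcal E')\le e^{-cn}$, as required.
\end{proof}

\section{Mean width, diameter and the density of coverings}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
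1) \emph{The lower bounds.}
By \eqref{eq:chain} it suffices to treat $\tw$. Let $\KK=(K_i)$ be a covering with $w(K_i)\le2$ for all $i$. We may assume that $D(\KK)<\infty$, so that each ball meets only finitely many of the sets. Proposition \ref{prop:local} gives, uniformly in $z\in\R^n$,
$$
\sum_{i:\,K_i\cap B(z,\delta)\ne\emptyset}F_{K_i}(z)\ge(1-o(1))n .
$$
We integrate this over $z\in B(0,r-\delta)$. Only the sets meeting $B(0,r)$ contribute, and by Lemma \ref{lem:integral}
$$
(4e+o(1))\,\omega_n\,\#\{i:K_i\cap B(0,r)\ne\emptyset\}\ge(1-o(1))\,n\,\omega_n(r-\delta)^n .
$$
Letting $r\to\infty$ with $n$ fixed, we obtain $D(\KK)\ge(\frac1{4e}-o(1))n$.

\smallskip
2) \emph{The centres for the upper bounds.}
We keep the notation of Section \ref{sec:poisson}. Let $\Lambda_0$ be a Poisson process of intensity $\theta/\omega_n$ in the cube $[0,10)^n$, and put $\Lambda:=\Lambda_0+10\Z^n$. Inside any fixed ball of radius $4$, the set $\Lambda$ is a Poisson process of the same intensity.

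Let $\NN:=n^{-3}\Z^n$. Every point of $\R^n$ is within distance $n^{-2}$ of $\NN$, and $\NN$ has $(10n^3)^n=e^{O(n\log n)}$ classes modulo $10\Z^n$. Put $N_0:=10^n\theta/\omega_n$ and $\ell:=\lceil\log^2n\rceil$. The following statements hold with probability tending to $1$.
\begin{itemize}
\item[(a)] $\#\Lambda_0\le e^\eta N_0$.
\item[(b)] For each $y\in\NN$ the ball $B(y,n^{1/n})$ contains at least $k$ points of $\Lambda$.
\item[(c)] No ball of radius $1/4$ contains more than $\ell$ points of $\Lambda$.
\end{itemize}
Indeed, (a) follows from Chebyshev's inequality. In (b) the number of points is a Poisson variable with mean $\theta n$, so it is less than $k$ with probability at most $e^{-\theta n/8}$. As to (c), each ball of radius $1/4$ lies in a ball $B(y,1/2)$ with $y\in\NN$, and the latter contains more than $\ell$ points with probability at most $(\theta2^{-n})^\ell$. In both cases a union bound over the classes of $\NN$ finishes the argument.

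A $10\Z^n$-periodic family with $J$ sets per period has density $J\theta/N_0$. Shrinking it by a factor $1+O(n^{-2})$ multiplies the density by $1+o(1)$. So we may allow an error of $O(n^{-2})$ in the diameter and in the mean width.

\smallskip
3) \emph{The upper bound for the diameter.}
Let $t=4$. For $y\in\NN$ let $\Lambda(y)$ be the set of the $k$ points of $\Lambda$ nearest to $y$, and let $\rho(y)$ be the largest of their distances from $y$. Under (b) we have $\rho(y)\le n^{1/n}$, and almost surely there are no ties. For $z\in\Lambda$ define
$$
X_z:=\{y\in\NN:\ z\in\Lambda(y),\text{ and $2z-y$ is not bad for $\Lambda$}\}.
$$

We claim that $\diam X_z\le2$ under (b). Let $y,y'\in X_z$ with $\rho(y)\le\rho(y')$, and put $a:=2z-y$. By the parallelogram law,
$$
|y-y'|^2=2|y-z|^2+2|y'-z|^2-|y'-a|^2\le4\rho(y')^2-|y'-a|^2 .
$$
Suppose that $|y-y'|>2$. Then
$$
1+\frac{|y'-a|^2}{4}<\rho(y')^2\le n^{2/n}\le1+\frac{3\log n}n .
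$$
In particular $n|y'-a|^2\le Q$. Fewer than $k$ points of $\Lambda$ are at distance less than $\rho(y')$ from $y'$. So $y'$ shows that $a$ is bad, which contradicts $y\in X_z$. The claim follows.

Next we show that the sets $X_z$ cover $\NN$ with probability tending to $1$. Fix $y\in\NN$ and put $m:=\lceil n^{2/5}\rceil$. Assume (b) and (c). Discard the points of $\Lambda(y)$ within distance $1/4$ of $y$. Then repeatedly select one of the remaining points and discard all points within distance $1/4$ of it. This selects at least $k/\ell-1\ge m$ points. Thus (b) and (c) imply the event
\begin{quote}
$\mathcal A_y$: the ball $B(y,R)$ contains at least $k$ points of $\Lambda$, and there are $z_1,\dots,z_m\in\Lambda(y)$ such that the points $y,z_1,\dots,z_m$ have mutual distances at least $1/4$.
\end{quote}
This event depends only on $\Lambda\cap B(y,R)$. We condition on that set, suppose that $\mathcal A_y$ holds, and fix $z_1,\dots,z_m$.

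The point $y$ and the points $a_j:=2z_j-y$ have mutual distances at least $1/2$, and the balls $B(a_j,R)$ lie in $B(y,4)$. Put
$$
U_j:=B(a_j,R)\setminus\Bigl(B(y,R)\cup\bigcup_{i\ne j}B(a_i,R)\Bigr).
$$
These sets are disjoint from each other and from $B(y,R)$. Therefore the sets $\Lambda\cap U_j$ are, conditionally, independent Poisson processes.

If two balls of radius $R$ have centres at least $1/2$ apart, their intersection lies in a ball of radius $(R^2-\frac1{16})^{1/2}$. Hence a Poisson process of intensity $\theta/\omega_n$ has on average at most
$$
m\theta\,\bigl(R^2-\tfrac1{16}\bigr)^{n/2}=o(1)
$$
points in $B(a_j,R)\setminus U_j$, and it has none there with probability at least $1/2$. Complete $\Lambda\cap U_j$ by an independent process of this kind. Proposition \ref{prop:bad} then gives
$$
\PP(a_j\text{ is bad for }\Lambda\cap U_j)\le2\exp(-n^{2/3}).
$$

If $y$ belongs to none of the sets $X_z$, then each $a_j$ is bad for $\Lambda$, and so for $\Lambda\cap U_j$. By independence,
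$$
\PP\Bigl(\mathcal A_y\text{ holds and }y\notin\bigcup_zX_z\Bigr)\le\bigl(2\exp(-n^{2/3})\bigr)^m\le\exp\bigl(-\tfrac12n^{16/15}\bigr).
$$
The sum of these probabilities over the $e^{O(n\log n)}$ classes of $\NN$ tends to $0$.

We can therefore fix a realization in which (a) and (b) hold and the $X_z$ cover $\NN$. The convex bodies $\conv X_z+n^{-2}B$, for $X_z\ne\emptyset$, form a periodic covering of $\R^n$. Their diameters are at most $2+2n^{-2}$, and the density is at most $e^\eta\theta$. Thus
$$
\td\le\Bigl(\frac4e\,e^{8\eta}+o(1)\Bigr)n .
$$

\smallskip
4) \emph{The upper bound for the mean width.}
Now let $t=1$. For $z\in\Lambda_0$ put
$$
b(z):=\sigma\bigl\{u\in S^{n-1}:\ z+u\text{ is bad for }\Lambda\setminus(z+10\Z^n)\bigr\}.
$$
By the Mecke equation and Proposition \ref{prop:bad},
$$
\E\sum_{z\in\Lambda_0}b(z)\le N_0\exp(-n^{2/3}).
$$
Call $z$ \emph{exceptional} if $b(z)>n^{-2}$. By Markov's inequality, we can fix a realization that satisfies (a) and (b) and has at most $n^{-5}N_0$ exceptional points.

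Let $V_z$ be the Voronoi cell of $z$ with respect to $\Lambda$. By (b) we have $V_z\subset B(z,R_1)$, where $R_1:=n^{1/n}+n^{-2}$. Suppose that $h_{V_z-z}(u)\ge1$ for a unit vector $u$, and take $y\in V_z$ with $\langle y-z,u\rangle\ge1$. For $a:=z+u$ and every $z'\in\Lambda$ we have
$$
1+|y-a|^2=|y-z|^2+2-2\langle y-z,u\rangle\le|y-z|^2\le|y-z'|^2 .
$$
Also $n|y-a|^2\le n(R_1^2-1)\le Q$. So $a$ is bad for $\Lambda$, and hence for every subset of $\Lambda$. Consequently, if $z$ is not exceptional, then
$$
w(V_z)\le2+2R_1b(z)\le2+4n^{-2}.
$$

The exceptional cells will be covered by balls. By a theorem of Rogers \cite{Rogers63}, for $n\ge9$ and $1<r<n$ a ball of radius $r$ can be covered by $Cn^{5/2}r^n$ unit balls, where $C$ is an absolute constant. Each exceptional cell therefore needs $O(n^{7/2})$ unit balls, which is $o(N_0)$ balls in total. Together with the remaining cells, and repeated periodically, they form a covering of density at most $(e^\eta+o(1))\theta$. Thus
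$$
\tw\le\Bigl(\frac1e\,e^{8\eta}+o(1)\Bigr)n .
$$
Since $\eta$ can be taken arbitrarily small in steps 3 and 4, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tiling}]
We may assume that $\lambda:=\frac12\sup_iw(K_i)$ is finite. Then the diameters of the cells are bounded, and the tiling has density $1$. The sets $\lambda^{-1}K_i$ form a covering of density $\lambda^n$ by convex sets of mean width at most $2$. By \eqref{eq:mainw},
$$
\lambda-1\ge\log\lambda\ge\frac{\log n-\log(4e)-o(1)}n .\qedhere
$$
\end{proof}

\begin{remark}
The two constants in \eqref{eq:mainw} differ by a factor of $4$, and those in \eqref{eq:maind} by a factor of $16$. We do not know whether $\tw/n$ and $\td/n$ converge.
\end{remark}

\end{document}
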